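\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Sal}{\widetilde{\mathrm{Sal}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Min}{Min}

\begin{document}

\title[Polynomial Contractibility and Acylindrical Hyperbolicity]{Polynomial Contractibility and Acylindrical Hyperbolicity of Artin Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a quantitative form of the $K(\pi,1)$-conjecture: in the universal cover of the Salvetti complex of any Artin group, every Lipschitz sphere bounds a ball with polynomially bounded Lipschitz constant. In particular, every Artin group has a polynomially bounded Dehn function. Moreover, we show that the Artin complex of an irreducible Artin group is CAT($-1$) unless the group is of finite or affine type. We deduce that every irreducible Artin group of infinite type is acylindrically hyperbolic.
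\end{abstract}

\maketitle

\section{Introduction}

For Artin groups of finite type, the work of Brieskorn and Saito \cite{BS} and of Deligne \cite{Del} provides both a finite classifying space and effective control over words. Much of the theory of Artin groups is an attempt to recover these two features in general.

The first is the subject of the $K(\pi,1)$-conjecture, which asserts that the universal cover $\Sal$ of the Salvetti complex is contractible. By a theorem of Dobrinskaya \cite{Dob}, reproved by Ozornova \cite{Ozo}, this holds exactly when the Artin monoid and the Artin group have the same classifying space. A proof of the conjecture has recently appeared in \cite{OAI1}.

The second feature leads to the question of how efficiently $\Sal$ can be contracted. For loops, this is measured by the Dehn function. It is at most quadratic for Artin groups of finite type \cite{Ch1}, of dimension two \cite{HO1} and of FC-type \cite{HO2}. To our knowledge, no polynomial bound has been established in general. Such a bound cannot come from a geometric action on a CAT(0) space, since some Artin groups have none \cite{OAI2}. Our first result supplies one. All Artin groups in this article have finite rank.

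\begin{ThmA}
For every Artin group and every $k\geq1$, there are constants $C,d$ such that each $\Lambda$-Lipschitz map $S^k\to\Sal$ extends to a $C(1+\Lambda)^d$-Lipschitz map on the unit $(k+1)$-ball. In particular, the Dehn function of every Artin group is bounded by a polynomial.
\end{ThmA}

The exponent depends on the group. We do not obtain the quadratic bound which is expected.

Our second result concerns the conjecture that irreducible Artin groups of rank at least two are acylindrically hyperbolic modulo their centers. It is known in finite type \cite{CW}, in affine type \cite{Cal}, in dimension two \cite{Vas}, and for large families with an infinite label \cite{CM,KO}. We use the Artin complex, which was studied for large type in \cite{CMV}.

\begin{ThmB}
Let $G$ be an irreducible Artin group which is neither of finite nor of affine type.
\begin{enumerate}
\item The Artin complex of $G$ has an invariant piecewise hyperbolic CAT($-1$) metric.
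\item The group $G$ is acylindrically hyperbolic.
\item Every element of $G$ normalizes a proper non-trivial parabolic subgroup or acts on the Artin complex as a loxodromic WPD element.
\end{enumerate}
\end{ThmB}

Together with \cite{CW} and \cite{Cal}, this settles the conjecture.

Both theorems rest on a curvature bound for finite Coxeter groups. The complement of the complexified mirrors carries a family of flat metrics $g_\kappa$, due to Couwenberg, Heckman and Looijenga \cite{CHL}. We need the completed universal covers to be CAT(0). For the Euclidean metric $g_0$, this is a conjecture of Allcock \cite{All} (cf.\ also \cite{PP}). It implies the conjecture of Charney and Davis \cite{CD} on Deligne complexes, of which some cases are proved in \cite{CD,Ch2,GH}. We need the whole family, with estimates, and give a complete proof. The point is that the unit spheres of the metrics $g_\kappa$ shrink monotonically to a point, at a polynomial rate. The proof of monotonicity was suggested by Hamilton's Harnack inequality \cite{Ham}, and its use adapts Bowditch's theory of shrinkable loops \cite{Bow}. We do not use \cite{OAI1}. The parabolic intersection theorem \cite{OAI3} enters only in part (3) of Theorem B.

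\subsection*{Overview}
Section \ref{s:artin} fixes the notation. In Section \ref{s:dunkl}, we describe the metrics $g_\kappa$ near the mirrors. Section \ref{s:ineq} contains the main inequality, and Section \ref{s:shrink} turns it into a shrinking family of metrics. In Section \ref{s:bigons}, we derive the curvature bound. Theorem A is proved in Section \ref{s:poly}, and Theorem B in Section \ref{s:hyp}.

\section{Artin Groups and Their Complexes}\label{s:artin}

Let $(m_{s,t})$ be a Coxeter matrix on a finite set $S$. For $T\subset S$, we write $G(T)$ and $W(T)$ for the Artin group and the Coxeter group. Let $S^f$ be the collection of those $T$ for which $W(T)$ is finite. By \cite{vdL}, the groups $G(T)$ embed in $G=G(S)$, and $G(T)\cap G(T')=G(T\cap T')$. Their conjugates are the \textbf{parabolic subgroups}. For metric geometry we refer to \cite{BH}.

Set $N_{s,t}=\cos(\pi/m_{s,t})$ for $s\neq t$ and $N_{s,s}=0$. Let $\lambda_T$ be the largest eigenvalue of the submatrix $N_T$. An irreducible $T$ is of finite type if $\lambda_T<1$ and of affine type if $\lambda_T=1$, and conversely. By the Perron--Frobenius theorem, its proper subsets satisfy $\lambda_{T'}<\lambda_T$.

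\begin{Definition}
Let $K_T=\R_{\geq0}^T$. Let $C_T$ be the quotient of $G(T)\times K_T$ in which $(g,Z)$ and $(g',Z)$ are identified if $g^{-1}g'\in G(\{s\mid Z_s=0\})$. This is the cone over a simplicial complex $\A_T$, the \textbf{Artin complex}. For $\lambda>\lambda_T$, the quadratic form $(\lambda-N_T)^{-1}$ on $K_T$ defines a piecewise Euclidean cone $C_T(\lambda)$. Its unit sphere is denoted by $\A_T(\lambda)$.
\end{Definition}

The walls of $K_T$ have normals with Gram matrix $\lambda-N_T$. Hence the links in $\A_T(\lambda)$ are the complexes $\A_{T'}(\lambda)$ with $T'\subsetneq T$. For reducible $T$, the complex $\A_T(\lambda)$ is the spherical join over the irreducible components. The complex $\A_T$ is simply connected if $|T|\geq 3$, and it is a tree if $G(T)$ is free of rank two.

The \textbf{Deligne complex} $\D$ is the realization of the poset of cosets $gG(T)$ with $T\in S^f$. We give it the piecewise Euclidean Moussong metric. By \cite[\S4.4]{CD}, it is CAT(0) if $\A_T(1)$ is CAT(1) for all $T\in S^f$.

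Let $U\subset\R^S$ be the interior of the Tits cone, and let $Y=U+i\R^S$. The group $W(S)$ acts properly on $Y$, and we fix a complete invariant Riemannian metric. Let $Y^\circ$ be the complement of the complexified mirrors. Then $Y^\circ/W(S)$ has fundamental group $G$ and is homotopy equivalent to the Salvetti complex, which is finite. Let $\widehat Y$ be the metric completion of the universal cover of $Y^\circ$.

Multiplication of imaginary parts by a positive number preserves $Y^\circ$. Letting this number tend to zero gives an equivariant, locally Lipschitz deformation retraction of $\widehat Y$ onto the preimage of $U$. This preimage is the part of $C_S$ lying over $K_S\cap U$, and it retracts in the same manner onto a copy of $\D$. If $W(S)$ is finite and $Y$ is Euclidean, the first retraction is a $1$-Lipschitz map onto $C_S(1)$. See \cite{CD} and \cite[\S7]{All}.

\section{Dunkl Metrics}\label{s:dunkl}

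In Sections \ref{s:dunkl}--\ref{s:bigons}, let $W$ be a finite real reflection group, acting unitarily on the complexification $V$. Write $V=V_0\oplus V_1\oplus\dots\oplus V_m$, where $V_0$ is fixed and the other summands belong to the irreducible factors of $W$. For a mirror $H=\ker\alpha_H$, let $\pi_H$ be the orthogonal projection onto $H^\perp$. On the complement $M$ of the mirrors, set
\[
\Omega=\sum_H\frac{d\alpha_H}{\alpha_H}\otimes\pi_H,\qquad u\circ v=\Omega(u)v,\qquad \nabla=\nabla^\kappa=d-\kappa\Omega .
\]
The product $\circ$ is symmetric, and the \textbf{Dunkl connection} $\nabla$ is flat and torsion-free \cite{CHL}. Let $e$ be the Euler field. The operator $P=\Omega(e)=\sum\pi_H$ acts on $V_j$ by a scalar $\eta_j$. Set $\eta=\eta(W)=\max\eta_j$.

A subscript $p$ will refer to the stabilizer $W_p$ of a point $p$. If $W$ is irreducible, $V_0=0$ and $p\neq0$, then $\eta(W_p)<\eta(W)$. Indeed, $P_p\leq P$, and a summand of $W_p$ on which equality holds would be $W$-invariant. From now on, ``irreducible'' includes the condition $V_0=0$.

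\begin{Theorem}[{\cite[\S3]{CHL}}]\label{t:CHL}
Let $W$ be irreducible of rank at least two. There is a real-analytic family of $W$-invariant, $\nabla^\kappa$-parallel Hermitian forms $h=h_\kappa$ on $TM$, for $0\leq\kappa\leq1/\eta$, which starts with the standard form. It is positive definite for $\kappa<1/\eta$, and semidefinite with kernel $\C e$ for $\kappa=1/\eta$.
\end{Theorem}

In rank one we take $h=|z|^{-2\kappa}|dz|^2$. For irreducible $W$ and $\kappa<1/\eta$, set
\[
g=\re h,\qquad \tau=1-\kappa\eta,\qquad E=e/\tau,\qquad \rho=r^2=h(E,E).
\]
Then $\nabla E=\mathrm{id}$, so $(M,g)$ is a flat cone with radius function $r$. For general $W$ we take the product of $V_0$ with these cones, and we mark the data of the factors by an index $j$. Let $X_\kappa(W)$ be the completion of the universal cover of $(M,g_\kappa)$. It is the Euclidean cone over its unit sphere $\Sigma_\kappa$.

We need the local product structure of \cite{CHL} together with its dependence on $\kappa$.

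\begin{Lemma}\label{l:chart}
Let $p\in V$, and let $\kappa$ range over a compact subinterval of $[0,1/\eta(W_p))$. There are $W_p$-equivariant biholomorphisms $\Phi$ from a ball about $0$ onto neighborhoods of $p$, holomorphic in $\kappa$, with $\Phi(0)=p$ and $\Phi^*\nabla=\nabla_p$. The vector field $\xi_\Phi=d\Phi^{-1}(\partial_\kappa\Phi)$ satisfies $\Phi^*\Omega=\Omega_p+\nabla^2\xi_\Phi$.
\end{Lemma}

\begin{proof}
Move the origin to $p$ and write $\Omega=\Omega_p+\Omega'$, where $\Omega'$ is holomorphic. The operators $k-\kappa\ad P_p$ and $k-\kappa P_p$ are invertible for $k\geq1$. Therefore the equations
\[
(\partial_e-\kappa\ad P_p)J=-\kappa J\Omega'(e),\qquad (\partial_e-\kappa P_p)y=(J-1)e
\]
have unique convergent power series solutions with $J(0)=1$ and $y=O(|z|^2)$. They are equivariant.

The form $dJ-\kappa(\Omega_pJ-J\Omega)$ is covariantly closed and vanishes on $e$. So its covariant Lie derivative along $e$ is zero. Its homogeneous expansion begins in a degree $k\geq1$, and the leading term is annihilated by $k-\kappa\ad P_p$. Hence the form is zero, and $J$ carries $\nabla$ to $\nabla_p$. The same argument now gives $\nabla_py=(J-1)\,dz$.

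Let $\omega=df_0$ be a $\nabla_p$-parallel $1$-form, and set $f_u=f_0+u\,\omega(y)$. Then $df_u=\omega J_u$ with $J_u=1+u(J-1)$, so $f_1$ is $\nabla$-affine. The function $f_u$ is constant along the flow of the time-dependent field $-J_u^{-1}y$. The time-one map of this flow is the required $\Phi$. The last assertion is the derivative of $\Phi^*\nabla=\nabla_p$ with respect to $\kappa$.
\end{proof}

We call $\Phi$ a \textbf{chart}. Being equivariant, it preserves the mirrors. Let $W$ be irreducible and $p\neq0$, and decompose $V$ under $W_p$, with coordinate $x$ on the fixed part. Then
\begin{equation}\label{e:split}
\Phi^*h=h^0\oplus\bigoplus_jc_jh_j,\qquad \Phi^*e=e^0+\tau\Big(x+\sum_jE_j\Big),
\end{equation}
where the form $h^0$, the vector $e^0\in V_0\setminus\{0\}$ and the numbers $c_j$ depend only on $\kappa$, and analytically so. For $\kappa=0$, Schur's lemma shows that every invariant parallel Hermitian form has this shape. The first formula follows for small $\kappa$ by semicontinuity, and in general by analyticity. The second holds because a parallel equivariant holomorphic vector field is a constant in $V_0$.

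Since $M\subset M_p$, the fundamental group of $M$ near $p$ injects into $\pi_1(M)$. So \eqref{e:split} shows that, over a neighborhood of $p$, the space $\Sigma_\kappa$ is locally isometric to the unit sphere of $X_\kappa(W_p)$.

We turn to estimates, for arbitrary $W$. Let $\ell_j=\sum\log|\alpha_H|$, summed over the mirrors of the $j$-th factor. Let $\ell=\sum\ell_j$ and $\psi_j=\partial_\kappa\rho_j$. Bounds are understood on the part of $M$ in a ball about $0$, uniformly for $\kappa$ in a compact subset of $[0,1/\eta)$. Holomorphic objects may depend holomorphically on $\kappa$. We call a function $F$ \textbf{tame} if $F$, $\nabla F$, $\nabla^2F$ and all $g(\nabla F,\nabla\ell_j)$ are bounded. Smooth functions of tame functions are tame.

\begin{Lemma}\label{l:tame}
Let $\xi,\zeta$ be equivariant holomorphic vector fields near $0$.
\begin{enumerate}
\item Invariant holomorphic functions are tame, and so is $h(\xi,\zeta)$.
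\item We have $|\Omega|+|\nabla^2\xi|+\exp(-a\ell)\leq C(1+|\nabla\ell|)$ for some $a>0$. The right-hand side is integrable.
\item We have $|\nabla\psi_j|\leq C$ and $|g(\nabla\psi_j,\nabla\ell_j)|\leq C(1+|\ell_j|)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We use induction on the rank. Note that (1) bounds $\nabla\xi$, since the Laplacian of $h(\xi,\xi)$ is a multiple of $|\nabla\xi|^2$. Invariant holomorphic germs are holomorphic functions of the basic invariants. Equivariant fields are generated over them by finitely many homogeneous polynomial fields. So we may assume that $W$ is irreducible and that the given functions and fields are homogeneous polynomials.

Near a point $p\neq0$ we use a chart and the statement for $W_p$. The function $\ell\circ\Phi-\ell_p$ is the real part of an invariant holomorphic function, hence tame. Thus (1) and (2) hold near $p$, by \eqref{e:split} and Lemma \ref{l:chart}. Furthermore,
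\[
\psi\circ\Phi=\partial_\kappa(\rho\circ\Phi)-2g(\xi_\Phi,E)
\]
differs from $\sum c_j\psi_j$ by a tame function. This gives (3) near $p$. By compactness, everything holds near the standard unit sphere of $V$. There $|\nabla\ell|$ is also bounded below, because $E\ell$ is a positive constant.

It remains to rescale. The functions in (1) are homogeneous of degree at least $2$ in $r$. The functions $|\Omega|$ and $|\nabla\ell|$ have degree $-1$, while $|\nabla^2\xi|$ and, for small $a$, $\exp(-a\ell)$ have degree at least $-1$. Finally, $\psi(uz)=u^{2\tau}(\psi(z)-2\eta\rho(z)\log u)$ for $u>0$. The three claims follow.
\end{proof}

\section{An Inequality for the Dunkl Product}\label{s:ineq}

The aim of this section is the following inequality.

\begin{Prop}\label{p:ineq}
Let $W$ be irreducible and $0\leq\kappa<1/\eta$. Then every tangent vector $v$ of $M$ satisfies
\[
|h(v\circ v,e)|\leq\eta\,h(v,v).
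\]
\end{Prop}

In rank one this is an equality, so let $n=\dim V\geq2$. We fix $\kappa$ and let $\Delta$ be the Laplacian of $g$. It acts on tensors componentwise in flat unitary coordinates. We will smooth the tensor $\Omega$ and apply a maximum principle to the $\bar\partial$-derivative of the result. Two lemmas deal with the mirrors.

\begin{Lemma}\label{l:max}
Let $u\geq0$ be continuous on $M$ with $\Delta u\geq u$ weakly. Assume that $u$ is bounded near each point which lies on exactly one mirror, and that $\int_{r\leq R}u^2$ is bounded by a polynomial in $R$. Then $u=0$.
\end{Lemma}

\begin{proof}
Let $\varphi\geq0$ be smooth on $M$ with bounded support, and let $\varphi,\nabla\varphi,\Delta\varphi$ be bounded. We claim that $\int u(\Delta\varphi-\varphi)\geq0$. We use induction on the largest complex codimension $k$ of an intersection of mirrors which meets the closure of the support. The case $k=0$ is the hypothesis.

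Using a partition of unity built from tame functions, we may work in one chart. There, the squared distance to the intersection is $\varrho=\sum c_j\rho_j$. We apply the induction hypothesis to $\chi\varphi$, where the cutoff $\chi$ vanishes for small $\varrho$ and tends to $1$ as $\delta\to0$. For $k=1$, let $\chi$ be a fixed function of $\log\varrho/\log\delta$. Then $\nabla\chi$ and $\Delta\chi$ tend to zero in $L^1$, and $u$ is bounded. For $k\geq2$, let $\chi$ be a fixed function of $\varrho/\delta^2$. Then $\nabla\chi$ and $\Delta\chi$ are $O(\delta^{-2})$ and are supported on a set of volume $O(\delta^4)$. So the error is at most a constant times the $L^2$-norm of $u$ on this set, which tends to zero. This proves the claim.

Now take $\varphi=(c+\rho)^{-q}$, with first $q$ and then $c$ large, so that $\Delta\varphi\leq\varphi/2$. Cutting off at infinity gives $\int u\varphi\leq0$.
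\end{proof}

\begin{Lemma}\label{l:edge}
Let $\nu\geq2$ and $k\in\{1,0,-1,-2\}$. Let $f(x,w)$ be a bounded solution of $\Delta f=f$, where $x$ lies in a ball of $\C^{n-1}$ and $w$ in the universal cover of a punctured disc. Assume $f(x,e^{2\pi i/\nu}w)=e^{2\pi ik/\nu}f(x,w)$. Then $\bar\partial f$ is bounded near $(0,0)$.
\end{Lemma}

\begin{proof}
Bounded subharmonic functions of $(x,w^\nu)$ obey the maximum principle across $w=0$, as one sees by adding $\varepsilon\log|w|$. Mollify $f$ in $x$, and apply this to $\chi^2|\nabla_xf|^2+C|f|^2$, where $\chi$ is a cutoff in $x$ and $|w|^2$. This bounds $\nabla_xf$ independently of the mollification. Repeating the argument bounds $\nabla_x^2f$.

Now fix $x$ and set $q=\partial f/\partial\bar w$. By the equation, $\partial q/\partial w$ is bounded. Integration by parts with a logarithmic cutoff shows that $q$ is square-integrable on a sector of angle $2\pi/\nu$. Choose $\gamma\in[0,\nu)$ congruent to $-k-1$ modulo $\nu$. Then $q=\bar w^\gamma Q(t)$, where $Q$ is a single-valued function of $t=w^\nu$, and
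\[
\partial Q/\partial t=O\big(|t|^{(1-\gamma)/\nu-1}\big).
\]
The Cauchy transform gives a function $Q_0$ with the same $t$-derivative. It is $O(1)$, $O(|\log|t||)$ or $O(|t|^{(1-\gamma)/\nu})$, according as $\gamma<1$, $\gamma=1$ or $\gamma>1$. In each case $\bar w^\gamma Q_0$ is bounded.

The difference $q-\bar w^\gamma Q_0$ is a series in powers of $\bar w$, with exponents in $-k-1+\nu\mathbb Z$. These exceed $-1$ by square-integrability. None lies in $(-1,0)$, by the assumptions on $k$ and $\nu$. So the difference is bounded, and the maximum principle makes the bound uniform in $x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:ineq}]
\emph{Step 1: smoothing.} Let $F_1$ be $\exp(a\ell)$ times the power of $r$ which makes it homogeneous of degree one. Since $\Delta\ell=0$ and $E\ell$ is constant,
\[
\Delta F_1=F_1\big(a^2|\nabla\ell|^2+\mathrm{const}\cdot r^{-2}\big).
\]
By Lemma \ref{l:tame}(2) and homogeneity, a suitable combination $F_2=C_1F_1+C_2r$ satisfies $0\leq F_2\leq Cr$ and $\Delta F_2\geq|\Omega|$. For large $C_3$, the function $F=C_3(4n+1+\rho)-F_2$ is then positive, and $(1-\Delta)F\geq|\Omega|$.

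Exhaust $M$ by relatively compact smooth domains which are invariant under $W$ and under scalars of modulus one. On each, solve $(1-\Delta)B=\Omega$ with zero boundary values. Kato's inequality gives $|B|\leq F$. For a radial cutoff $\chi$, integration by parts gives
\[
\int\chi^2|\nabla B|^2\leq2\int\chi^2|\Omega|F+4\int|\nabla\chi|^2F^2 .
\]
A subsequence converges to a smooth solution $B$ on $M$ with the same invariance. It satisfies $|B|\leq C(1+\rho)$, and $\int_{r\leq R}|\nabla B|^2$ is polynomially bounded.

\emph{Step 2: positivity.} Define the tensor
\[
\Theta(u,v,\bar y,\bar z)=h\big((\nabla_{\bar y}B)(u,v),z\big).
\]
Since $\Omega$ is holomorphic, $\Delta\Theta=\Theta$. Let $\mathcal P$ be the closed convex cone generated by the tensors $\alpha\otimes\alpha\otimes\bar\alpha\otimes\bar\alpha$, where $\alpha$ is a complex linear form. It is invariant under parallel transport. The function $\delta=\operatorname{dist}(\Theta,\mathcal P)$ is locally a supremum of constant linear functionals of $\Theta$. Hence $\Delta\delta\geq\delta$, and $\delta\leq C|\nabla B|$.

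Consider a point on exactly one mirror. A chart provides flat unitary coordinates $(x,w)$, where $w$ is a multiple of $\alpha_H^{1-\kappa}$. Continuing to the image under the reflection multiplies $w$ by $e^{2\pi i/\nu}$, where $\nu=2/(1-\kappa)\geq2$. An equivariant holomorphic field is a combination of the $\partial_{x_i}$ and $w\partial_w$ with coefficients holomorphic in $(x,w^\nu)$. Its second derivatives are therefore bounded. By Lemma \ref{l:chart},
\[
\Omega=\frac{T}{w}+O(1),\qquad T=\frac{dw\otimes dw\otimes\partial_w}{1-\kappa}.
\]
Let $K=2K_0(|w|)$, where $K_0$ is the modified Bessel function. Then $K>0$, $\Delta K=K$ and $\partial_wK=-1/w+O(1)$. So $B-\Omega-(\partial_wK)T$ is a bounded solution of $\Delta f=f$. It is invariant under the reflection. Its components thus satisfy the hypotheses of Lemma \ref{l:edge}, with $k$ the number of upper indices $w$ minus the number of lower indices $w$. We conclude that
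\[
\Theta=\frac{K}{4(1-\kappa)}\,dw\otimes dw\otimes d\bar w\otimes d\bar w+O(1).
\]
So $\delta$ is bounded near this point. By Lemma \ref{l:max}, we have $\Theta\in\mathcal P$ everywhere.

\emph{Step 3: integration along rays.} Choose flat coordinates with $E=z$, and set $B_u(z)=uB(uz)$. This is unchanged if $u$ is rotated in the complex plane. Hence, for real $u>0$,
\[
\partial_uB_u(z)=2u\,(\nabla_{\bar z}B)(uz).
\]
The function $I(u)=\re\big[h(B_u(v,z),v)-h(B_u(v,v),z)\big]$ therefore has derivative
\[
2u\re\big[\Theta_{uz}(v,z,\bar z,\bar v)-\Theta_{uz}(v,v,\bar z,\bar z)\big].
\]
This expression is non-negative on the generators of $\mathcal P$. Since $B$ is bounded near the origin, $I(u)\to0$ as $u\to0$. So $I\geq0$.

Finally, $B_u-\Omega=u^{-4}\Delta^2(B_u-\Omega)$, and $B_u=O(u^3)$ on compact subsets of $M$. Thus $B_u\to\Omega$ as distributions when $u\to\infty$. We obtain
\[
\re h(v\circ v,E)\leq h(v\circ E,v)=\frac\eta\tau\,h(v,v).
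\]
Multiplying $v$ by a unit complex number finishes the proof.
\end{proof}

\section{Shrinking the Spheres}\label{s:shrink}

We write $d_\kappa$ for the length metric of $\Sigma_\kappa$.

\begin{Prop}\label{p:shrink}
Let $W$ be irreducible of rank at least two. The spaces $\Sigma_\kappa$ can be identified in such a way that, for $0\leq\kappa\leq\kappa'<1/\eta$,
\[
\frac{\tau(\kappa')}{\tau(\kappa)}\,d_\kappa\leq d_{\kappa'}\leq d_\kappa,\qquad d_\kappa\leq C\tau(\kappa)^{1/4}d_0 .
\]
\end{Prop}

\begin{proof}
Set $b(u,v)=h(u\circ v,e)/\eta$. This form is complex bilinear and symmetric, and $b(v,e)=h(v,e)$. Differentiating $\nabla^2\rho=2g$ with respect to $\kappa$ gives
\[
\partial_\kappa g=\tfrac12\nabla^2\psi+\frac\eta\tau\re b .
\]
Hence the time-dependent vector field $\Xi=-\frac14\nabla\psi-\frac{\eta}{2\tau}E$ satisfies
\begin{equation}\label{e:var}
\partial_\kappa g+L_\Xi g=-\frac\eta\tau\,(g-\re b).
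\end{equation}
From $e\rho=2\tau\rho$ we get $E\psi=2\psi-2\eta\rho/\tau$, and so $\psi+\Xi\rho=0$. Thus the flow of $\Xi$ preserves the equation $\rho=1$. On this locus $|\Xi\ell|\leq C(1+|\ell|)$, by Lemma \ref{l:tame}(3). Therefore no trajectory reaches a mirror, in either direction of time, while $\kappa<1/\eta$. We use the flow to identify the loci $\rho=1$, and then their universal covers.

By Proposition \ref{p:ineq}, we have $0\leq g-\re b\leq2g$. Integrating \eqref{e:var} gives the first pair of inequalities, so the identifications extend to the completions.

For the last inequality, we show that $|b(v,v)|\leq C\tau\,h(v,v)$ whenever $h(v,e)=0$ and $\tau$ is small. Since $b(ie,ie)=-h(e,e)$, this gives $g-\re b\geq g/2$ on the tangent spaces of the sphere for small $\tau$, and the inequality follows from \eqref{e:var}.

By homogeneity it suffices to work in a chart at a point $p\neq0$. As $\eta(W_p)<\eta$, Lemmas \ref{l:chart} and \ref{l:tame} apply to $W_p$ up to $\tau=0$. Let $\|\cdot\|$ be the norm of the product metric for $W_p$. By Theorem \ref{t:CHL}, we have $h^0(\cdot,e^0)=O(\tau)$. Hence $h(u,e)=O(\tau)\|u\|$ by \eqref{e:split}. Writing $\xi_j$ for the components of $\xi_\Phi$, we also have
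\[
\eta\,b(u,u)=h^0\big(\nabla^2\xi_0(u,u),e^0+\tau x\big)+\tau\sum_jc_j\,h_j\big(u_j\circ u_j+\nabla^2\xi_j(u,u),E_j\big).
\]
Here $\xi_0$ has tame entries, and $h_j(u_j\circ u_j,E_j)$ is controlled by Proposition \ref{p:ineq}. The tensor $h_j(\nabla^2\xi_j,E_j)$ is the $(2,0)$-part of the Hessian of the tame function $h_j(\xi_j,E_j)$. So $b(u,u)=O(\tau)\|u\|^2$.

Next, \eqref{e:split} gives $h(e,e)=c\tau+O(\tau^2)$, where $c\geq0$ is locally constant and hence constant. Suppose $c=0$. Then $\rho$ converges locally uniformly on $V\setminus\{0\}$ as $\tau\to0$. The limit is plurisubharmonic and $\C^*$-invariant, hence constant. But its Levi form on $M$ is $h_{1/\eta}\neq0$. So $c>0$.

Now write $v=u+\mu e$, where the $V_0$-component of $u$ lies in a fixed hyperplane transverse to $e^0$. On such vectors, $h(u,u)$ is comparable to $\|u\|^2$ up to $\tau=0$, by Theorem \ref{t:CHL}. If $h(v,e)=0$, then
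\[
b(v,v)=b(u,u)-\frac{h(u,e)^2}{h(e,e)},\qquad h(v,v)=h(u,u)-\frac{|h(u,e)|^2}{h(e,e)}.
\]
Both fractions are $O(\tau)\|u\|^2$, and the claim follows.
\end{proof}

\section{Short Bigons}\label{s:bigons}

Let $\Sigma$ be a complete, locally CAT(1) length space, and let $X$ be its Euclidean cone. A \textbf{bigon} is a pair of rectifiable paths in $X$ with common endpoints $x,y\neq0$. Its \textbf{ratio} is the larger of the two lengths, divided by $|x|+|y|$. A path is \textbf{short} if its length is less than $|x|+|y|$, and a bigon is short if both its sides are. Every point $z$ of a path $\alpha$ from $x$ to $y$ satisfies
\begin{equation}\label{e:apex}
2|z|\geq|x|+|y|-\operatorname{length}(\alpha).
\end{equation}

The space $X\setminus\{0\}$ is locally CAT(0). By \cite[II.4.3]{BH}, the map which sends a local geodesic in this space to its pair of endpoints is a local homeomorphism. Moreover, a small displacement of an endpoint changes neither the position nor the length of the local geodesic by more than that displacement.

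Given a short path $\alpha$, we lift $u\mapsto(x,\alpha(u))$ to a family of local geodesics $c_u$, with $c_0$ constant. Then $c_u$ is no longer than $\alpha|_{[0,u]}$. By \eqref{e:apex}, the family stays a definite distance from the apex. By completeness, it exists for all $u\in[0,1]$. We call $c_1$ the \textbf{straightening} of $\alpha$. A short bigon is \textbf{trivial} if its sides have the same straightening.

\begin{Lemma}\label{l:bigon}\hspace*{\fill}
\begin{enumerate}
\item In a continuous one-parameter family of short bigons, either all are trivial or none is.
\item A trivial bigon can be deformed to one with equal sides through bigons of no larger ratio.
\item A bigon of ratio less than $1-\delta$ is trivial if the projections of its sides to $\Sigma$ are homotopic, with fixed endpoints, through paths of length at most $\delta$.
\item If all short bigons are trivial, then $\Sigma$ is CAT(1).
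\end{enumerate}
\end{Lemma}

\begin{proof}
In (1), the two straightenings vary continuously and lift the same path of endpoints. So they agree everywhere or nowhere. For (2), use the concatenations of $c_u$ with $\alpha|_{[u,1]}$. For (3), combine the given homotopy with the linear interpolation of the two radius functions. The radii are at most $|x|+|y|$, so all resulting paths are short, and (1) applies.

In (4), let $d(x,y)<|x|+|y|$. There is exactly one short local geodesic from $x$ to $y$, and no short path is shorter. So it is the unique geodesic, and it depends continuously on $x$ and $y$. Consequently, points of $\Sigma$ at distance less than $\pi$ are joined by unique geodesics, which vary continuously. Alexandrov's patchwork \cite[II.4.9]{BH} shows that $\Sigma$ is CAT(1).
\end{proof}

\begin{Theorem}\label{t:cat}
The space $X_\kappa(W)$ is CAT(0) for $0\leq\kappa<1/\eta$.
\end{Theorem}

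\begin{proof}
We use induction on the rank and may assume that $W$ is irreducible. In rank one, $\Sigma_\kappa$ is a line. In higher rank, $\Sigma_\kappa$ is locally CAT(1) by induction and Berestovskii's theorem \cite[II.3.14]{BH}. It is simply connected, because loops can be pushed into its regular part.

We use the identifications of Proposition \ref{p:shrink}. Let $\beta$ be a bigon of ratio $L<1$ for the parameter $\kappa_0$. Its ratio is at most $L$ for all $\kappa\geq\kappa_0$. Using broken geodesics, we find a homotopy between the projections of its sides through paths of bounded length. These lengths tend to zero uniformly as $\kappa\to1/\eta$. By Lemma \ref{l:bigon}(3), the bigon $\beta$ is trivial for $\kappa$ close to $1/\eta$.

Suppose $\beta$ is trivial for $\kappa'$, and let $\kappa\in[\kappa_0,\kappa']$ satisfy $L\,\tau(\kappa)/\tau(\kappa')<1$. The deformation of Lemma \ref{l:bigon}(2) for $\kappa'$ consists of bigons which are short for $\kappa$. So $\beta$ is trivial for $\kappa$. Finitely many such steps lead back to $\kappa_0$. By Lemma \ref{l:bigon}(4), the space $\Sigma_{\kappa_0}$ is CAT(1), so its cone is CAT(0).
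\end{proof}

A $1$-Lipschitz retract of a CAT(0) space is CAT(0). By Section \ref{s:artin}, the case $\kappa=0$ therefore gives the following, as observed in \cite{All}.

\begin{Cor}\label{c:deligne}
The complexes $\A_T(1)$ with $T\in S^f$ are CAT(1), and $\D$ is CAT(0).
\end{Cor}

The other values of $\kappa$ allow us to extend maps while staying in the sphere.

\begin{Cor}\label{c:ext}
Let $W$ be irreducible and $D\geq1$. Every $\Lambda$-Lipschitz map from a subset of $\R^q$ to $\Sigma_0$ whose image has diameter at most $D$ extends to a $C\Lambda D^4$-Lipschitz map $\R^q\to\Sigma_0$.
\end{Cor}

\begin{proof}
This is clear in rank one. Otherwise choose $\kappa$ with $\tau$ a small constant times $D^{-4}$. By Proposition \ref{p:shrink}, the image lies in a $d_\kappa$-ball of radius $1$. The Busemann function of the ray through its center is at most $-\cos1$ on the image. The corresponding closed horoball in $X_\kappa(W)$ is a complete CAT(0) space on which $r\geq\cos1$. By the Kirszbraun theorem of \cite{LS}, the map extends to a $\Lambda$-Lipschitz map from $\R^q$ into this horoball. Project radially and use $d_0\leq d_\kappa/\tau$.
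\end{proof}

\section{Polynomial Contractibility}\label{s:poly}

We return to an arbitrary Artin group and prove Theorem A. We first fill a sphere in $\widehat Y$. Then we push the filling off the mirrors in finitely many steps, each at polynomial cost.

By a \textbf{flat} we mean the fixed set $L\subset Y$ of a finite irreducible parabolic subgroup $W_L$ of $W(S)$. Let $L^\perp\subset\C^S$ be the invariant complement of the fixed subspace, with the Hermitian norm given by the Coxeter form. Let $\Gamma\subset W(S)$ be a torsion-free normal subgroup of finite index.

Distinct flats in one $\Gamma$-orbit are disjoint. Indeed, suppose that $L$ meets $\gamma L$, and let $t\in W_L$ be a reflection. Then $t\gamma t\gamma^{-1}$ lies in $\Gamma$ and fixes a point of $Y$, so it is trivial. Hence $\gamma L=L$.

List the $\Gamma$-orbits of flats as $\mathcal L_1,\dots,\mathcal L_q$, in order of non-increasing rank of $W_L$. Let $Y_i$ be the complement in $Y$ of the flats in the first $i$ orbits. Thus $Y_0=Y$ and $Y_q=Y^\circ$. Fix $k\geq1$ and an equivariant Lipschitz homotopy equivalence $\iota$ from $\Sal$ to the universal cover of $Y^\circ$. We replace the ball by the cube $I=[0,1]^{k+1}$.

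\begin{Prop}\label{p:push}
For $0\leq i\leq q$, there are a compact subset of $Y_i/\Gamma$ and a polynomial $p_i$ with the following property. If $f\colon\partial I\to\Sal$ is $\Lambda$-Lipschitz, then $\iota f$ extends to a $p_i(\Lambda)$-Lipschitz map $u\colon I\to\widehat Y$ whose image lies over this compact set.
\end{Prop}

\begin{proof}
Let $i=0$. Since $\Sal$ is cocompact, the retractions of Section \ref{s:artin} give a Lipschitz homotopy from $\iota$ to a map into $\D$. The complex $\D$ is cocompact, and it is CAT(0) by Corollary \ref{c:deligne}. Coning along geodesics gives the extension, with $p_0$ linear.

Assume the statement for $i-1$. Let $Z\subset Y_{i-1}$ be the preimage of the compact set, and let $L\in\mathcal L_i$.

\emph{Step 1: tubes.} At a point $z\in L\cap Y_{i-1}$, the group $W_L$ is an irreducible factor of the stabilizer of $z$, because the flats of larger rank have been removed. So each mirror through $z$ contains $L$ or is parallel to $L^\perp$.

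Choose $\Gamma$-equivariantly an open neighborhood $L'$ of $L\cap Z$ in $L$ whose closure is a cocompact subset of $L\cap Y_{i-1}$. Let $B$ be the $\varepsilon$-ball in $L^\perp$. For small $\varepsilon$, the closures of the tubes $L'\times B$ have the following properties, by cocompactness.
\begin{itemize}
\item They are disjoint, lie in $Y_{i-1}$, and miss the image of $\Sal$.
\item They meet only mirrors which contain $L$ or are parallel to $L^\perp$.
\item The sets $\partial L'\times\overline B$ miss $Z$.
\end{itemize}
Let $\nu$ be the norm of the $L^\perp$-coordinate on the tubes, and let $\nu=\varepsilon$ elsewhere. This function is Lipschitz on $Z$.

The part of a tube which lies in $Y^\circ$ is a product $L'^\circ\times B^\circ$. The linear projection to $L^\perp$ maps all of $Y^\circ$ to the mirror complement of $W_L$. So on each component of this product, the kernel of the map of fundamental groups to $\pi_1(Y^\circ)$ lies in the first factor. Hence each component of the preimage of the tube in $\widehat Y$ is a product $\widehat L\times\widehat B$, where $\widehat B$ is the $\varepsilon$-ball about the apex of $X_0(W_L)$. The metric is locally bi-Lipschitz to the product metric, with uniform constants. The group $\pi_1(B^\circ)$ acts on $\widehat Y$ by deck transformations. It preserves the component, acts trivially on $\widehat L$, and acts cocompactly on the sphere $\Sigma_0$ of $X_0(W_L)$.

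\emph{Step 2: changing the filling.} Let $u$ be the given extension, with Lipschitz constant $\Lambda'\geq1$. Subdivide $I$ into cubes of side comparable to $1/\Lambda'$, so that $\nu u$ varies by less than $\varepsilon/4$ on each. Consider the closed cubes on which $\nu u$ takes a value at most $\varepsilon/2$. Let $A$ be a component of their union, and let $A'$ be the union of the cubes not in $A$.

On $A$ we have $\nu u<3\varepsilon/4$. So $A$ misses $\partial I$, and $u(A)$ lies in a single product $\widehat L\times\widehat B$. On $A\cap A'$ we have $\nu u>\varepsilon/2$. There the $\widehat B$-coordinate of $u$ has an angular part $\theta\colon A\cap A'\to\Sigma_0$, which is $C\Lambda'$-Lipschitz on each cell. The image of each component of $A\cap A'$ therefore has diameter at most $C\Lambda'^{\,k+1}$.

The images of different components may be far apart, and we correct this first. Since $A$ is connected and $H_1(I)=0$, the Mayer--Vietoris sequence shows that each component of $A'$ contains exactly one component of $A\cap A'$. On each component of $A'$ which does not contain $\partial I$, we compose $u$ with an element of $\pi_1(B^\circ)$. By cocompactness, we can choose these elements so that the whole image of $\theta$ has diameter at most $C\Lambda'^{\,k+1}$. This does not change the projection of $u|_{A'}$ to $Y$, its Lipschitz constants on cubes, or its $\widehat L$-coordinate on $A\cap A'$.

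Disjoint cells are at distance at least $1/(C\Lambda')$. So $\theta$ is now $C\Lambda'^{\,k+2}$-Lipschitz for the Euclidean metric. By Corollary \ref{c:ext}, it extends over $A$ with Lipschitz constant $C\Lambda'^{\,5k+6}$. Redefine $u$ on $A$ by keeping its $\widehat L$-coordinate, and taking the radius $\max(\nu u,\varepsilon/2)$ and the angular part $\theta$ in $\widehat B$. The new map agrees on $A\cap A'$ with the map on $A'$.

We do this for all components $A$ in turn. Apart from deck transformations, the map on each cube is changed at most once. The result has the same boundary values and a polynomially bounded Lipschitz constant. It lies over the union of $Z$ and the tubes, and it satisfies $\nu u\geq\varepsilon/2$. So it lies over a fixed compact subset of $Y_i/\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Apply Proposition \ref{p:push} with $i=q$. The map $\iota$ has an equivariant homotopy inverse which is Lipschitz on cocompact sets. Their composite is homotopic to the identity of $\Sal$ by an equivariant Lipschitz homotopy. This turns $u$ into the required extension of $f$.

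A null-homotopic word of length $n$ defines an $O(n)$-Lipschitz loop. A $\Lambda$-Lipschitz filling of this loop yields a van Kampen diagram of area $O(\Lambda^2+n)$. So the case $k=1$ bounds the Dehn function.
\end{proof}

\section{Hyperbolic Metrics on Artin Complexes}\label{s:hyp}

We apply the argument of Section \ref{s:bigons} a second time, now with the parameter $\lambda$.

\begin{Prop}\label{p:lambda}
The complex $\A_T(\lambda)$ is CAT(1) whenever $\lambda\geq1$ and $\lambda>\lambda_T$.
\end{Prop}

\begin{proof}
We use induction on $|T|$. We may assume that $T$ is irreducible and $|T|\geq2$. By the link condition \cite[II.5.2]{BH}, all complexes $\A_T(\lambda)$ in the given range are locally CAT(1). Let $\beta$ be a bigon of ratio $L<1$ in $C_T(\lambda_0)$. We have to show that it is trivial. Replacing its sides by their straightenings, we may assume that they are piecewise linear. Fix $L'\in(L,1)$.

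If $T\in S^f$, set $\lambda_1=1$. Otherwise $\lambda_T\geq1$, and we will choose $\lambda_1$ slightly larger than $\lambda_T$. Divide $[\lambda_1,\lambda_0]$ into intervals of a small length $\varepsilon$. In the next two paragraphs, constants may depend on $\lambda_1$.

For such an interval $[\lambda-\varepsilon,\lambda]$, set $Q=\lambda-N_T$ and $J=(1-\varepsilon Q^{-1})^{1/2}$. Then $J$ is a linear isometry from the form $Q^{-1}$ to the form $(Q-\varepsilon)^{-1}$. The matrix $Q^{-1}$ has non-negative entries, and $1-J$ is a power series in $Q^{-1}$ with non-negative coefficients. So $JZ\leq Z$ entrywise for $Z\in K_T$. Let $f(Z)$ be the point of $K_T$ nearest to $JZ$ for the form $(Q-\varepsilon)^{-1}$. It satisfies
\[
f(Z)=JZ+(Q-\varepsilon)\mu,\qquad \mu\geq0,\qquad \mu_sf(Z)_s=0 .
\]
If $f(Z)_s>0$, then $\mu_s=0$, and so $f(Z)_s\leq(JZ)_s\leq Z_s$. Thus $f$ maps each face of $K_T$ into itself. It therefore defines a $1$-Lipschitz map $C_T(\lambda)\to C_T(\lambda-\varepsilon)$.

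We have $|JZ-f(Z)|\leq|JZ-Z|=O(\varepsilon)|Z|$, and $JZ-f(Z)$ is orthogonal to $f(Z)$. So $f$ changes norms by a factor $1-O(\varepsilon^2)$. For small $\varepsilon$, the successive images $\beta=\beta_0,\beta_1,\dots,\beta_m$ all have ratio at most $L'$. The linear homotopy from the identity to $f$ increases ratios by a factor of at most $1+O(\varepsilon)$, and so does the change between the two metrics. Suppose $\beta_{i+1}$ is trivial for $\lambda-\varepsilon$. By Lemma \ref{l:bigon}(1), so is $\beta_i$. By parts (2) and (1), the bigon $\beta_i$ is then trivial for $\lambda$. So it suffices to show that $\beta_m$ is trivial in $C_T(\lambda_1)$.

For $T\in S^f$, this follows from Corollary \ref{c:deligne}. Otherwise, let $v$ be the positive unit eigenvector of $N_T$. As $\lambda_1\to\lambda_T$, the form $(\lambda_1-\lambda_T)(\lambda_1-N_T)^{-1}$ tends to $\langle v,Z\rangle^2$, which is positive on $K_T\setminus\{0\}$. Hence the Lipschitz constant of the identity $\A_T(\lambda_0)\to\A_T(\lambda_1)$ tends to zero.

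Keep the radius functions of $\beta_m$, and move its projection to that of $\beta$ along geodesics inside the simplices. The simplices and the projection of $\beta$ become arbitrarily small as $\lambda_1\to\lambda_T$. So the ratio stays below $L'+o(1)$, uniformly in $\varepsilon$. Since $\A_T$ is simply connected, Lemma \ref{l:bigon}(3) shows that the resulting bigon is trivial for $\lambda_1$ close to $\lambda_T$. Hence so is $\beta_m$.
\end{proof}

Recall that a loxodromic isometry $g$ is \textbf{WPD} if, for each point $x$ and each $D$, there is an $n$ such that only finitely many group elements move both $x$ and $g^nx$ by at most $D$. A group which is not virtually cyclic is acylindrically hyperbolic if it acts on a hyperbolic space with a loxodromic WPD element \cite[Theorem 1.2]{Osin}.

\begin{proof}[Proof of Theorem B]
(1) We have $|S|\geq3$ and $\lambda_S>1$. Choose $\lambda\in(1,\lambda_S)$ larger than $\lambda_T$ for all $T\subsetneq S$. The matrix $\lambda-N$ has non-positive off-diagonal entries and a negative eigenvalue, and its proper principal submatrices are positive definite. So it is the Gram matrix of a compact hyperbolic simplex. Give every chamber of $\A=\A_S$ this shape. The links are the complexes $\A_T(\lambda)$, which are CAT(1) by Proposition \ref{p:lambda}. As $\A$ is simply connected, it is CAT($-1$).

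Every element of $G$ now has a fixed point or a unique axis \cite{Bri}. We will use the standard convexity of distance functions in CAT($-1$) spaces: if $A$ is closed and convex, then
\begin{equation}\label{e:sinh}
\varphi''\geq\varphi\quad\text{along geodesics, where }\varphi=\sinh d(\cdot,A).
\end{equation}

\emph{Claim.} An element with axis $c$ is WPD if some segment $c[-t,t]$ has trivial pointwise stabilizer.

The orbit of any point of $\A$ is uniformly discrete. So the orbits of $c(t)$ and of $c(-t)$ are $3\varepsilon$-separated for some $\varepsilon>0$. Fix $D$, and let $h\in G$ move both $c(R)$ and $c(-R)$ by at most $D$. Then $h$ moves $c(\pm t)$ by at most $D$. For large $R$, the points $hc(\pm t)$ are also within $\varepsilon$ of the axis, by \eqref{e:sinh}. The $\varepsilon$-neighborhood of a compact segment contains only finitely many points of these two orbits. Since $h$ is determined by $hc(\pm t)$, the claim follows.

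(2) Points inside a chamber have trivial stabilizer. So it suffices to find an axis which meets the interior of a chamber.

Consider the billiard flow in the hyperbolic simplex. It preserves a finite measure, and almost every trajectory is defined for all time and avoids the faces of codimension two. Such a trajectory lifts to a local geodesic of $\A$, which passes to an adjacent chamber at each reflection. This lift is a geodesic. By Poincar\'e recurrence, we can choose the trajectory to start at an interior point $o$ and to return arbitrarily close to its initial vector at arbitrarily late times.

At such a time, the lift lies in a chamber containing a translate $go$. Geodesics with nearby endpoints stay close. Hence the direction from $o$ to $go$ is close to the initial vector, and the direction from $o$ to $g^{-1}o$ is close to its opposite. So for each $\delta>0$ we find $g$ such that $d(o,go)\geq1$ and the angle at $o$ between $go$ and $g^{-1}o$ exceeds $\pi-\delta$.

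By comparison, $o$ is within $O(\delta)$ of the midpoint of $[g^{-1}o,go]$. The three points $o$, $go$ and $g^{-1}o$ have the same distance $a$ from $\Min(g)$. By \eqref{e:sinh},
\[
\sinh(a-O(\delta))\leq\frac{\sinh a}{\cosh(1/2)} ,
\]
which forces $a=O(\delta)$. For small $\delta$, the set $\Min(g)$ thus meets the interior of a chamber. As $g\neq1$, it is an axis. Finally, $G$ is not virtually cyclic, since it contains $\mathbb Z^2$ or a free group of rank two.

(3) An element with a fixed point lies in a conjugate of some $G(S\setminus\{s\})$, and so normalizes it. Let $g$ have an axis $c$, and suppose that $g$ is not WPD. By the claim, the pointwise stabilizers of the segments $c[-t,t]$ are all non-trivial. They are parabolic, since intersections of parabolic subgroups are parabolic \cite{OAI3}. A parabolic subgroup contained in another is a parabolic subgroup of it \cite{BP}. So the rank drops at each proper inclusion, and this descending chain stabilizes. The pointwise stabilizer of $c$ is therefore a proper non-trivial parabolic subgroup, and $g$ normalizes it.
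\end{proof}

\end{document}
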